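\documentclass{siamart251216}

\usepackage{amssymb,mathtools}
\usepackage{algpseudocode}

\newsiamremark{remark}{Remark}

\newcommand{\T}{\mathcal T}
\newcommand{\Sp}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\Pol}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Exponential Convergence of $hp$-AFEM with Maximum Marking and without Coarsening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential convergence of an $hp$-adaptive finite element method ($hp$-AFEM) that never coarsens. The method solves Poisson's equation on a polygon with conforming elements of variable degree, and it uses maximum marking with any parameter in $(0,1]$. For piecewise analytic solutions with point singularities, the energy error is at most $C\exp(-bN^{1/3})$, where $N$ is the number of degrees of freedom. This is the rate of the a priori theory on geometric meshes, but the algorithm is given no information about the singularities. For every square integrable load, $N$ exceeds the size of the best $hp$-partition of comparable total error $\varepsilon$ by at most a factor of order $\log^3(1/\varepsilon)$. The proof bounds the number of bisections by an integral-sum argument with constants independent of the polynomial degree. The required degree-independent saturation estimate on triangles is obtained by averaging moment-preserving projections.
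\end{abstract}

\begin{keywords}
$hp$-adaptive finite element method, exponential convergence, maximum marking, saturation, degree-robust a posteriori error estimate
\end{keywords}

\begin{MSCcodes}
65N15, 65N30, 65N50, 41A10
\end{MSCcodes}

\section{Introduction}\label{sec:intro}

The $hp$ version of the finite element method varies both the mesh size and the polynomial degree. For elliptic problems with analytic data on a polygon, Guo and Babu\v ska~\cite{GB1986,BG1988} proved the error bound $C\exp(-bN^{1/3})$ in terms of the number $N$ of degrees of freedom. Their meshes are graded geometrically towards singular points that are known in advance. An $hp$-adaptive method has to find such meshes from a posteriori information. Exponential convergence of these methods is routinely observed~\cite{MW2001,MM2014,DESV2018}, and its proof is a long-standing problem.

There are two kinds of $hp$-adaptive algorithms. The first kind repeats the steps
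\[
 \text{SOLVE}\ \longrightarrow\ \text{ESTIMATE}\ \longrightarrow\ \text{MARK}\ \longrightarrow\ \text{REFINE}
\]
and produces nested spaces. Gui and Babu\v ska~\cite{GuiB1986} analyzed such a loop for a model singularity in one dimension. Error reduction was proved or certified in~\cite{DH2007,BD2011,BPS2013,DESV2018}, without an exponential bound in terms of $N$. The second kind includes a coarsening step that can undo earlier decisions. Canuto, Nochetto, Stevenson, and Verani~\cite{CNSV2017a} proved instance optimality in one and two dimensions for a method that repeatedly rebuilds the partition with Binev's near-best tree algorithm~\cite{Binev2018}.

For a fixed polynomial degree, coarsening is known to be unnecessary. Optimal algebraic rates for bulk marking were proved in~\cite{Stevenson2007,CKNS2008}, and for every bulk parameter below one in~\cite{DS2026}. Instance optimality of a modified maximum strategy was proved in~\cite{DKS2016}. The dependence of convergence and optimality on the fixed degree is studied in~\cite{CDGV2026}. Recently, Li~\cite{Li2026} proved optimal rates for standard maximum marking. He bounds the largest indicator from below in terms of the energy and then estimates the number of marked elements by an integral over energy levels. These results concern algebraic rates or fixed degrees, and they do not give exponential convergence.

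In the present work, we prove the bound $C\exp(-bN^{1/3})$ for an $hp$ loop without coarsening (Theorem~\ref{thm:exp}). To our knowledge, this is the first such result in more than one dimension. The loop marks vertex patches by the maximum strategy. On a marked patch, it raises the degree if the degree is below a cap, and it bisects otherwise. The cap is doubled as the error estimator decreases.

Our starting point is the integral-sum argument of~\cite{Li2026}, which needs two changes. First, a comparison with a single best mesh at each iteration loses a factor $\log(1/\varepsilon)$ in the exponential regime, and this would lower the exponent $1/3$ to $1/4$. We compare instead with the minimizers of a penalized error, as in cost-complexity pruning of trees~\cite{BFOS1984}, and integrate over the penalty. Second, all constants must be independent of the degree. This requires a degree-robust saturation estimate. In~\cite{CNSV2017b}, such an estimate was reduced to problems on a reference triangle and supported by computations. We prove the estimate that we need in Lemma~\ref{lem:sat}.

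One may ask what the loop does when the solution is not piecewise analytic. Theorem~\ref{thm:near} shows that, for every $f\in L^2(\Omega)$, it competes with all $hp$-partitions up to a factor $\log^3(1/\varepsilon)$ in the number of degrees of freedom. The competitors may be nonconforming and may have arbitrary degrees.

Section~\ref{sec:exp} states the algorithm and proves exponential convergence. Section~\ref{sec:near} treats arbitrary loads. Section~\ref{sec:robust} proves the two degree-independent estimates on which both results rest.

\section{Exponential convergence}\label{sec:exp}
\subsection{Model problem and basic estimates}
Let $\Omega\subset\mathbb R^2$ be a bounded polygonal Lipschitz domain and let $0\ne f\in L^2(\Omega)$. We write $\|\cdot\|_\omega$ for the $L^2(\omega)$ norm and omit $\omega=\Omega$. The solution $u\in H^1_0(\Omega)$ satisfies
\[
 (\nabla u,\nabla v)=(f,v),\qquad v\in H^1_0(\Omega).
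\]
Fix a conforming triangulation $\T_0$ with a labeling for newest vertex bisection. A \emph{partition} is obtained from $\T_0$ by finitely many bisections, and a \emph{mesh} is a conforming partition. All triangles that arise are uniformly shape regular. For a mesh $\T$ and degrees $p_T\ge1$, set
\[
 V(\T,p)=\{v\in H^1_0(\Omega):v|_T\in\Pol_{p_T}\text{ for all }T\in\T\}.
\]
We write $V^P(\T)$ if all degrees equal $P$.

For a vertex $z$ of $\T$, let $\omega_z$ be the interior of the union of the triangles containing $z$, and let $V_z^P=V^P(\T)\cap H^1_0(\omega_z)$. Fix an integer $k\ge1$. Applying $2k$ generations of bisection to each triangle of $\omega_z$ divides every edge into $2^k$ equal parts, so it gives a conforming triangulation of $\omega_z$. Let $W_z^P\subset H^1_0(\omega_z)$ be the space of piecewise polynomials of degree $P$ on this triangulation. Then $V_z^P\subset W_z^P$.

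Constants hidden in $\lesssim$ depend only on $\T_0$ and $k$, unless a subscript indicates otherwise. They never depend on polynomial degrees.

At iteration $\ell$, the algorithm has a mesh $\T_\ell$, a cap $P_\ell$, and degrees $p_T\le P_\ell$. Let $V_\ell=V(\T_\ell,p)$, let $u_\ell\in V_\ell$ be the Galerkin solution, and define
\[
 R_\ell(v)=(f,v)-(\nabla u_\ell,\nabla v),\qquad
 \osc_P(T)^2=|T|\,\|f-\Pi_Pf\|_T^2,
\]
where $\Pi_P$ is the $L^2$ projection onto $\Pol_P$. As in~\cite{MNS2003}, the indicator at $z$ is computed from one local Galerkin problem:
\begin{equation}\label{eq:indicator}
 \eta_\ell(z)^2=\sup_{0\ne v\in W_z^{P_\ell}}\frac{R_\ell(v)^2}{\|\nabla v\|^2}
 +\sum_{T\ni z}\osc_{P_\ell}(T)^2,\qquad
 \eta_\ell^2=\sum_z\eta_\ell(z)^2.
\end{equation}
We call $z$ \emph{full} if $p_T=P_\ell$ for all $T\in\T_\ell$ containing $z$. Marking uses the weighted indicators
\[
 \widehat\eta_\ell(z)^2=
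 \begin{cases}\eta_\ell(z)^2,&z\text{ full},\\
 \#\T_\ell\cdot\eta_\ell(z)^2,&\text{otherwise},\end{cases}
 \qquad
 \mu_\ell=\max_z\widehat\eta_\ell(z)^2.
\]
The weight gives priority to raising degrees.

\begin{algorithm}[htbp]
\caption{$hp$-\textsf{AFEM} with maximum marking}\label{alg:hp}
\begin{algorithmic}[1]
\Require Mesh $\T_0$ with all degrees $1$, cap $P_0=1$, parameter $0<\theta\le1$, integer $k$.
\For{$\ell=0,1,2,\ldots$}
 \State \textbf{SOLVE:} compute $u_\ell\in V_\ell$.
 \State \textbf{ESTIMATE:} compute $\eta_\ell(z)$ for all vertices $z$ of $\T_\ell$.
 \If{$\eta_\ell\le2^{-P_\ell}\|f\|$}
  \State set $P_{\ell+1}=2P_\ell$ and keep the mesh and the degrees.
 \Else
  \State \textbf{MARK:} mark all $z$ with $\widehat\eta_\ell(z)\ge\theta\max_y\widehat\eta_\ell(y)$. Let $\M_\ell^h$ be the set of full marked vertices and $\M_\ell^p$ the set of the other marked vertices.
  \State \textbf{REFINE:} raise $p_T$ by one if $p_T<P_\ell$ and $T$ has a vertex in $\M_\ell^p$. Apply $2k$ generations of bisection to each $T$ with a vertex in $\M_\ell^h$, and take the coarsest conforming closure. Children inherit the degree. Set $P_{\ell+1}=P_\ell$.
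 \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

We set $\M_\ell^h=\emptyset$ when the cap is doubled. The spaces $V_\ell$ are nested, so the energy
\[
 E_\ell=\|\nabla(u-u_\ell)\|^2+\sum_{T\in\T_\ell}\osc_{P_\ell}(T)^2
\]
is nonincreasing. Since each triangle lies in three patches,
\begin{equation}\label{eq:efficiency}
 \eta_\ell^2\le3E_\ell\le3E_0\lesssim\|f\|^2.
\end{equation}
If $z\in\M_\ell^h$, then $W_z^{P_\ell}\subset V_{\ell+1}$. Hence the supremum in~\eqref{eq:indicator} is at most $\|\nabla(u_{\ell+1}-u_\ell)\|_{\omega_z}^2$. Bisection at least halves the squared oscillation of a triangle. Galerkin orthogonality and the marking rule therefore give the discrete efficiency
\begin{equation}\label{eq:descent}
 E_\ell-E_{\ell+1}\ge\tfrac16\sum_{z\in\M_\ell^h}\eta_\ell(z)^2
 \ge\tfrac16\theta^2\mu_\ell\,\#\M_\ell^h.
\end{equation}

The next two propositions are proved in Section~\ref{sec:robust}. The first is the reliability of~\eqref{eq:indicator}, uniformly in the degree.

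\begin{proposition}\label{prop:rel}
There is an integer $k_0$, depending only on $\T_0$, such that for $k\ge k_0$,
\[
 |R_\ell(v)|\lesssim\sum_z\eta_\ell(z)\|\nabla v\|_{\omega_z},\qquad v\in H^1_0(\Omega).
\]
\end{proposition}

The second compares conforming and elementwise approximation. It is due to Veeser~\cite{Veeser2016} for fixed degree and to Vohral\'ik~\cite{Vohralik2024} in degree-robust form. We include a short proof in two dimensions.

\begin{proposition}\label{prop:local}
For every mesh $\T$ and every $P\ge1$, there is $v\in V^P(\T)$ such that
\[
 \|\nabla(u-v)\|_T\lesssim\sum_{T'\in\T,\ T'\cap T\ne\emptyset}\ \min_{\pi\in\Pol_P}\|\nabla(u-\pi)\|_{T'},\qquad T\in\T.
\]
\end{proposition}

From now on, $k\ge k_0$. Proposition~\ref{prop:rel} with $v=u-u_\ell$ gives $E_\ell\lesssim\eta_\ell^2$. If $P_L\ge2$, then $\eta_j\le2^{-P_L/2}\|f\|$ at the iteration $j<L$ of the last doubling. Together with~\eqref{eq:efficiency} for $P_L=1$, this shows
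\begin{equation}\label{eq:cap}
 E_L\lesssim2^{-P_L}\|f\|^2,\qquad L\ge0.
\end{equation}

We also use two known results. By~\cite{SMPZ2008}, every $w\in V^P(\T)$ has a splitting
\begin{equation}\label{eq:split}
 w=w_0+\sum_zw_z,\quad w_0\in V^1(\T),\quad w_z\in V_z^P,\quad
 \sum_z\|\nabla w_z\|^2\lesssim\|\nabla w\|^2.
\end{equation}
Each vertex in $\M_\ell^h$ prescribes a bounded number of bisections, so the closure estimate~\cite{BDD2004,KPP2013} gives
\begin{equation}\label{eq:closure}
 \#\T_L-\#\T_0\lesssim\sum_{\ell<L}\#\M_\ell^h.
\end{equation}

\subsection{The counting argument}
For a triangle $T$ and a partition $\Sp$, define
\[
 e_P(T)=\min_{\pi\in\Pol_P}\|\nabla(u-\pi)\|_T^2+\osc_P(T)^2,\qquad
 e_P(\Sp)=\sum_{T\in\Sp}e_P(T),
\]
and let $n(\Sp)=\#\Sp-\#\T_0$. For nonoverlapping descendants $T_i$ of $T$, we have $\sum_ie_P(T_i)\le e_P(T)$. Moreover, $e_{P_\ell}(\T_\ell)\le E_\ell$. The number of bisections needed for the accuracy $t>0$ with degree $P$ is
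\[
 n_P(t)=\min\{n(\Sp):e_P(\Sp)\le t\}<\infty.
\]

Fix $P$. For $\lambda>0$, choose a partition $\Sp_\lambda$ that attains
\[
 G(\lambda)=\min_{\Sp}\big(e_P(\Sp)+\lambda\,n(\Sp)\big),
 \qquad\text{and set}\quad\Phi(\lambda)=e_P(\Sp_\lambda).
\]
For $\lambda$ bounded away from zero, only finitely many partitions can compete with $\T_0$. Thus $G$ is bounded, concave, and locally piecewise affine, with $G'(\lambda)=n(\Sp_\lambda)$ except at the break points. Comparing $\Sp_\lambda$ with $\Sp_{\lambda'}$ for $\lambda<\lambda'$ gives $n(\Sp_\lambda)\ge n(\Sp_{\lambda'})$ and then $\Phi(\lambda)\le\Phi(\lambda')$. Since $(G(\lambda)/\lambda)'=-\Phi(\lambda)/\lambda^2$ almost everywhere,
\begin{equation}\label{eq:G}
 \int_\lambda^\infty\frac{\Phi(s)}{s^2}\dd s=\frac{G(\lambda)}{\lambda}.
\end{equation}

The first lemma bounds the energy in terms of the largest indicator.

\begin{lemma}\label{lem:largest}
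There are constants $C_1,C_2\ge1$, depending only on $\T_0$ and $k$, such that if $P_\ell=P$ and $\mu_\ell>0$, then
\[
 E_\ell\le C_1\big(\Phi(C_2\mu_\ell)+\mu_\ell\big).
\]
\end{lemma}

\begin{proof}
Take $v\in V^P(\T_\ell)$ from Proposition~\ref{prop:local}. Then $\|\nabla(v-u_\ell)\|^2\lesssim E_\ell$ and
\[
 \|\nabla(u-u_\ell)\|^2=R_\ell(u-v)+R_\ell(v-u_\ell).
\]
Apply~\eqref{eq:split} to $w=v-u_\ell$. The residual vanishes on $w_0$, and on $w_z$ for every full $z$, because these functions belong to $V_\ell$. There are at most $3\#\T_\ell$ other vertices, and each has $\eta_\ell(z)^2\le\mu_\ell/\#\T_\ell$. Hence $R_\ell(v-u_\ell)\lesssim(\mu_\ell E_\ell)^{1/2}$.

Let $\bar\eta_T$ be the largest $\eta_\ell(z)$ over the vertices $z$ with $\overline{\omega_z}\cap T\ne\emptyset$. Then $\bar\eta_T^2\le\mu_\ell$, and $\sum_T\bar\eta_T^2\lesssim E_\ell$ by~\eqref{eq:efficiency}. We estimate $R_\ell(u-v)$ by Propositions~\ref{prop:rel} and~\ref{prop:local}. Since also $\osc_P(T)^2\le\bar\eta_Te_P(T)^{1/2}$, we obtain
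\begin{equation}\label{eq:localrel}
 E_\ell\lesssim\sum_{T\in\T_\ell}\bar\eta_Te_P(T)^{1/2}+(\mu_\ell E_\ell)^{1/2}.
\end{equation}

Let $\mathcal B$ be the set of triangles of $\T_\ell$ that are bisected in the construction of $\Sp_\lambda$. For $T\in\mathcal B$, replacing the descendants of $T$ in $\Sp_\lambda$ by $T$ lowers $n$ by at least one and raises $e_P$ by at most $e_P(T)$. Minimality therefore gives $e_P(T)\ge\lambda$, and so
\[
 \sum_{T\in\mathcal B}\bar\eta_Te_P(T)^{1/2}
 \le(\mu_\ell/\lambda)^{1/2}\sum_{T\in\mathcal B}e_P(T)\le(\mu_\ell/\lambda)^{1/2}E_\ell.
\]
Every other $T\in\T_\ell$ is contained in a triangle of $\Sp_\lambda$. Thus $\sum_{T\notin\mathcal B}e_P(T)\le\Phi(\lambda)$, and~\eqref{eq:localrel} becomes
\[
 E_\ell\lesssim(\mu_\ell/\lambda)^{1/2}E_\ell+\big(\Phi(\lambda)E_\ell\big)^{1/2}+(\mu_\ell E_\ell)^{1/2}.
\]
Choose $\lambda=C_2\mu_\ell$ with $C_2$ large enough to absorb the first term.
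\end{proof}

We now apply the integral-sum argument. Set $c_*=1/(6C_1)$.

\begin{lemma}\label{lem:count}
For $L\ge0$ and $P\in\{1,2,4,\ldots\}$, let $t=\max\{E_L,4^{-P}\|f\|^2\}$. Then
\[
 \sum_{\ell<L,\ P_\ell=P}\#\M_\ell^h\lesssim\theta^{-2}\big(P+n_P(c_*t)\big).
\]
Moreover, $P_\ell\to\infty$ and $E_\ell\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $I$ be the set of iterations $\ell<L$ with $P_\ell=P$ in which REFINE is executed. For $\ell\in I$, we have $\mu_\ell>0$. Monotonicity, \eqref{eq:efficiency}, and the test in the algorithm give $E_\ell\ge t/3$. Write $n=n_P(c_*t)$, so that
\[
 \Phi(\lambda)\le G(\lambda)\le c_*t+\lambda n.
\]
Lemma~\ref{lem:largest} yields $t/3\le t/6+C_1(C_2n+1)\mu_\ell$, that is,
\[
 \mu_\ell\ge\mu_*:=\frac{c_*t}{C_2n+1},\qquad\ell\in I.
\]
For $\mu>0$, let $j$ be the first index in $I$ with $\mu_j\le\mu$, if there is one. By monotonicity of the energy and of $\Phi$,
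\[
 \sum_{\ell\in I,\ \mu_\ell\le\mu}(E_\ell-E_{\ell+1})\le E_j
 \le C_1\Phi(C_2\mu)+\min\{C_1\mu,E_0\}.
\]
We use~\eqref{eq:descent}, the identity $1/\mu_\ell=\int_{\mu_\ell}^\infty\mu^{-2}\dd\mu$, and~\eqref{eq:G} to obtain
\begin{align*}
 \frac{\theta^2}{6}\sum_{\ell\in I}\#\M_\ell^h
 &\le\sum_{\ell\in I}\frac{E_\ell-E_{\ell+1}}{\mu_\ell}
 \le\int_{\mu_*}^\infty\frac{C_1\Phi(C_2\mu)+\min\{C_1\mu,E_0\}}{\mu^2}\dd\mu\\
 &\lesssim\frac{G(C_2\mu_*)}{\mu_*}+1+\log_+\frac{E_0}{\mu_*}.
\end{align*}
The first term on the right is at most $2C_2n+1$. Since $E_0\lesssim\|f\|^2\le4^Pt$, the logarithm is $\lesssim P+\log(n+2)$. This proves the estimate.

The bound is at most a constant times $\theta^{-2}(P+n_P(c_*4^{-P}\|f\|^2))$, which is independent of $L$. Thus, if the cap were never doubled beyond some value $P$, the meshes would have bounded cardinality. This is impossible, because $\sum_Tp_T\le P\,\#\T_\ell$ and every execution of REFINE increases $\sum_Tp_T$. Hence $P_\ell\to\infty$, and $E_\ell\to0$ by~\eqref{eq:cap}.
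\end{proof}

We call $u$ \emph{piecewise analytic} if there are a finite nonempty set $\Sigma\subset\overline\Omega$ and constants $0<\beta\le1$ and $C_u$ such that
\begin{equation}\label{eq:analytic}
 |\partial^\alpha u(x)|\le C_u^{|\alpha|}\,|\alpha|!\,\dist(x,\Sigma)^{\beta-|\alpha|},\qquad|\alpha|\ge1,
\end{equation}
in the interior of each triangle of $\T_0$, away from $\Sigma$. If $f$ is analytic on $\overline\Omega$, then~\eqref{eq:analytic} holds with $\Sigma$ the set of corners of $\Omega$. This is the pointwise form of the regularity theorem of~\cite{BG1988}. In general, the points of $\Sigma$ need not be mesh vertices.

\begin{theorem}\label{thm:exp}
Let $u$ be piecewise analytic, $0<\theta\le1$, and $k\ge k_0$. There are $C,b>0$, depending only on $u$, $\theta$, $k$, and $\T_0$, such that Algorithm~\ref{alg:hp} satisfies, for every $L\ge0$,
\[
 \|\nabla(u-u_L)\|\le C\exp\big(-b\,(\dim V_L)^{1/3}\big)
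 \quad\text{and}\quad
 \|\nabla(u-u_L)\|\le C\exp\big(-b\,L^{1/2}\big).
\]
\end{theorem}

\begin{proof}
Constants in this proof may depend on $u$. We first show that
\begin{equation}\label{eq:geometric}
 n_P\big(c_*4^{-P}\|f\|^2\big)\lesssim_uP,\qquad P\ge1.
\end{equation}
Let $0<\delta\le1$ and $h_*=\delta^22^{-P/\beta}$. Starting from $\T_0$, bisect a triangle $T$ whenever
\[
 \diam T>\max\{\delta\dist(T,\Sigma),\,h_*\}.
\]
Call the resulting partition $\Sp$. In each generation, $O(\delta^{-2})$ triangles are bisected. Hence $n(\Sp)\lesssim_u\delta^{-2}(P+\log(1/\delta))$.

Suppose that $T\in\Sp$ satisfies $\diam T\le\delta\dist(T,\Sigma)$. Taylor's formula and~\eqref{eq:analytic}, applied to $\nabla u$ and to $f=-\Delta u$, give
\[
 e_P(T)\le(C\delta)^{2P}\int_T\dist(x,\Sigma)^{2\beta-2}\dd x.
\]
The integrand is integrable over $\Omega$. All other triangles of $\Sp$ have diameter at most $h_*$ and lie within distance $2h_*/\delta$ of $\Sigma$. For them, we use $e_P(T)\le\|\nabla u\|_T^2+h_*^2\|f\|_T^2$. Altogether,
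\[
 e_P(\Sp)\lesssim_u(C\delta)^{2P}+(h_*/\delta)^{2\beta}+h_*^2
 \lesssim_u(C\delta)^{2P}+\delta^{2\beta}4^{-P}.
\]
A sufficiently small $\delta$, independent of $P$, proves~\eqref{eq:geometric}.

Summing Lemma~\ref{lem:count} over $P=1,2,4,\ldots,P_L$ and using~\eqref{eq:closure} gives $\#\T_L\lesssim_{u,\theta}P_L$. Consequently,
\[
 \dim V_L\lesssim P_L^2\,\#\T_L\lesssim_{u,\theta}P_L^3.
\]
Each iteration doubles the cap or increases $\sum_Tp_T$. Therefore $L\le\log_2P_L+P_L\#\T_L\lesssim_{u,\theta}P_L^2$. Both assertions now follow from~\eqref{eq:cap}.
\end{proof}

\section{Nearly optimal spaces for arbitrary loads}\label{sec:near}
In this section, we only assume $f\in L^2(\Omega)$. Lemma~\ref{lem:count} compares the adaptive mesh with partitions of degree $P$. To allow competitors of higher degree, we trade their degree for bisections.

\begin{lemma}\label{lem:subdivide}
Let $T$ be a triangle of a partition, $q\ge1$, and $0<\delta\le1/2$. With $\lesssim\delta^{-2}q^2\log(2q/\delta)$ bisections, $T$ can be divided into triangles $T'$ containing points $x_{T'}$ with the following property. If $\pi\in\Pol_q$, $P\ge1$, and $\pi_{T'}$ is the Taylor polynomial of $\pi$ of degree $P-1$ at $x_{T'}$, then
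\[
 \sum_{T'}\|\pi-\pi_{T'}\|_{T'}^2\lesssim\delta^{2P}q^4\|\pi\|_T^2.
\]
\end{lemma}

\begin{proof}
Scale $T$ to unit area, and let $\lambda_1,\lambda_2,\lambda_3$ be its barycentric coordinates. Baran's formula for the extremal function of a simplex~\cite{Baran1992} states that
\[
 |\pi(\zeta)|\le\big(s+\sqrt{s^2-1}\big)^q\|\pi\|_{L^\infty(T)},\qquad
 s=\sum_i|\lambda_i(\zeta)|,\quad\zeta\in\mathbb C^2.
\]
Set $\rho(x)=q^{-1}\min_i\lambda_i(x)^{1/2}+q^{-2}$. For $a>0$ and $y\in\mathbb C$,
\[
 |a+y|-\operatorname{Re}(a+y)\le\min\{2|y|,\,|y|^2/(2a)\}.
\]
Thus $x\in T$ and $|\zeta-x|\le\rho(x)$ imply $s-1\lesssim q^{-2}$, and hence $|\pi(\zeta)|\lesssim\|\pi\|_{L^\infty(T)}$.

Bisect a descendant $T'$ whenever $\diam T'>\delta\min_{T'}\rho$. The bisected triangles of a generation with diameters of order $h$ satisfy $h\gtrsim\delta q^{-2}$. They lie in a strip along $\partial T$ of area $\lesssim(qh/\delta)^2+h$. Their number is therefore $\lesssim\delta^{-2}q^2$, and there are $\lesssim\log(2q/\delta)$ generations.

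For each final triangle, choose any $x_{T'}\in T'$. Cauchy's estimates on complex lines through $x_{T'}$ give $|\pi-\pi_{T'}|\lesssim\delta^P\|\pi\|_{L^\infty(T)}$ on $T'$. The inverse estimate $\|\pi\|_{L^\infty(T)}\lesssim q^2\|\pi\|_T$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:near}
Let $0<\theta\le1$, $k\ge k_0$, and $E_L>0$. Let $\Sp$ be any partition with degrees $q_T\ge1$ such that $\sum_{T\in\Sp}e_{q_T}(T)\le c_*E_L/4$. Then Algorithm~\ref{alg:hp} satisfies
\[
 \dim V_L\lesssim\theta^{-2}\Big(1+\log_+\frac{\|f\|^2}{E_L}\Big)^3\sum_{T\in\Sp}q_T^2.
\]
\end{theorem}

\begin{proof}
Write $N=\sum_Tq_T^2$. For $P$ and $t$ as in Lemma~\ref{lem:count}, we claim that
\begin{equation}\label{eq:convert}
 n_P(c_*t)\lesssim PN.
\end{equation}

Suppose first that $q_T>4^P$ for some $T$. On a polygon, $\|u\|_{H^{3/2}(\Omega)}\lesssim\|f\|$; see~\cite{Grisvard1985}. A uniform partition of size $h$ therefore has $e_P\le e_1\lesssim h\|f\|^2$. Taking $h$ of order $4^{-P}$ gives $n_P(c_*t)\lesssim16^P\le N$.

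Now suppose that $q_T\le4^P$ for all $T$. Subdivide each $T\in\Sp$ by Lemma~\ref{lem:subdivide} with $q=q_T$, and call the resulting partition $\Sp'$. Let $\pi_T\in\Pol_{q_T}$ minimize $\|\nabla(u-\pi)\|_T$, so that $\|\nabla\pi_T\|_T\le\|\nabla u\|_T$. We apply the lemma to the components of $\nabla\pi_T$ and to $\Pi_{q_T}f$. The Taylor polynomial of $\nabla\pi_T$ of degree $P-1$ is the gradient of a polynomial of degree $P$. Hence
\[
 e_P(\Sp')\le2\sum_{T\in\Sp}e_{q_T}(T)+C\delta^{2P}4^{4P}\|f\|^2
 \le\tfrac12c_*E_L+\tfrac12c_*4^{-P}\|f\|^2\le c_*t
\]
for a small $\delta$ independent of $P$. Since $\log q_T\lesssim P$, we have $n(\Sp')\lesssim PN$. This proves~\eqref{eq:convert}.

Lemma~\ref{lem:count}, \eqref{eq:closure}, and $\#\T_0\le N$ now give $\#\T_L\lesssim\theta^{-2}P_LN$. Thus $\dim V_L\lesssim\theta^{-2}P_L^3N$, and~\eqref{eq:cap} bounds $P_L$ as asserted.
\end{proof}

In particular, if the best $hp$-partitions of size $N$ have total error $O(N^{-s})$, then $E_L^{1/2}=O\big((N_L/\log^3N_L)^{-s}\big)$ with $N_L=2+\dim V_L$. The same algorithm thus attains every algebraic rate up to a logarithmic factor.

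\section{Estimates independent of the degree}\label{sec:robust}
It remains to prove Propositions~\ref{prop:rel} and~\ref{prop:local}. In this section, hidden constants depend only on $\T_0$.

\subsection{Traces and liftings}
We parametrize each edge $F$ affinely over $(0,1)$ and use the $H^{1/2}_{00}$ norm
\[
 \|g\|_{00}^2=\|g\|_{H^{1/2}(0,1)}^2+\int_0^1\frac{g(s)^2}{s(1-s)}\dd s.
\]
We need two classical facts about a triangle $T$ and a degree $q$.
\begin{itemize}
\item[(L1)] A polynomial $g$ of degree $q$ on an edge of $T$ that vanishes at the endpoints has an extension $v\in\Pol_q$ that vanishes on the other two edges and satisfies $\|\nabla v\|_T\lesssim\|g\|_{00}$; see~\cite{BCMP1991}.
\item[(L2)] For $\rho\in\Pol_q$, there is $\sigma\in\Pol_{q+1}^2$ with $\operatorname{div}\sigma=\rho$ and
\[
 \|\sigma\|_T\lesssim\sup_{0\ne v\in H^1_0(T)}(\rho,v)_T/\|\nabla v\|_T.
\]
This follows from the regularized Poincar\'e operator of~\cite{CM2010}.
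\end{itemize}

If $T$ has vertices $z,z_1,z_2$, we use the coordinates
\[
 x=z+r\big((1-t)(z_1-z)+t(z_2-z)\big),\qquad0\le r,t\le1.
\]
Then $r=1-\varphi_z$, where $\varphi_z$ is the hat function at $z$, and
\begin{equation}\label{eq:polar}
 \|\nabla v\|_T^2\eqsim\int_0^1\!\!\int_0^1\big(r|\partial_rv|^2+r^{-1}|\partial_tv|^2\big)\dd t\dd r.
\end{equation}
Consequently, if $d$ is the difference of any two of the functions $v(\cdot,0)$, $v(\cdot,1)$, and $\int_0^1v(\cdot,t)\dd t$, then
\begin{equation}\label{eq:hardy}
 \int_0^1\frac{d(r)^2}{r}\dd r\lesssim\|\nabla v\|_T^2.
\end{equation}
The use of such averages around a vertex follows~\cite{SMPZ2008}.

\subsection{Moment-preserving operators}
The operators in the next lemma are de la Vall\'ee Poussin means of weighted projections. The proof uses the fact that the unstable parts of the individual projections are nearly orthogonal, so that averaging controls them.

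\begin{lemma}\label{lem:moments}
Let $m\ge1$.
\begin{itemize}
\item[(a)] For $w\in H^1_0(T)$, there is $Qw\in\Pol_{2m+2}\cap H^1_0(T)$ with $w-Qw\perp\Pol_m$ and $\|\nabla Qw\|_T\lesssim\|\nabla w\|_T$.
\item[(b)] For $w\in H^{1/2}_{00}(0,1)$, there is $Qw\in\Pol_{2m+1}$, vanishing at $0$ and $1$, with $w-Qw\perp\Pol_m$ and $\|Qw\|_{00}\lesssim\|w\|_{00}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), we may assume that $T$ is the reference triangle, and we set $B=\lambda_1\lambda_2\lambda_3$. In (b), set $B=s(1-s)$. Unmarked norms are $L^2$ norms on the triangle or the interval, and $\|v\|_*^2=\int v^2/B$.

For $w\in L^2$, define $S_nw\in B\,\Pol_n$ by $w-S_nw\perp\Pol_n$. Let $S_{-1}=0$ and $w_n=S_nw-S_{n-1}w$. Since $w_n\in B\,\Pol_n$ and $w_n\perp\Pol_{n-1}$, the $w_n$ are mutually orthogonal for $\|\cdot\|_*$. Thus
\begin{equation}\label{eq:bessel}
 \sum_{i\le n}\|w_i\|_*^2=\|S_nw\|_*^2=(w,S_nw/B).
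\end{equation}
We set $Q=m^{-1}\sum_{n=m}^{2m-1}S_n$. It has the stated range and preserves the stated moments.

If $y\in\Pol_{n+2}$ vanishes at $0$ and $a$, then
\[
 \int_0^a|y'|^2\dd s\le(n+1)(n+2)\int_0^a\frac{y^2}{s(a-s)}\dd s.
\]
Indeed, the integrated Legendre polynomials on $(0,a)$ solve $s(a-s)y''=-i(i+1)y$ and diagonalize both sides. On the triangle, we apply this inequality on the segments parallel to each edge and use $B\le\lambda_i\lambda_j$. In both cases, we obtain
\begin{equation}\label{eq:inverse}
 \|\nabla v\|\lesssim(n+1)\|v\|_*,\qquad v\in B\,\Pol_n.
\end{equation}

(a) Since $B\ge\frac13\min_i\lambda_i^2$, Hardy's inequality gives $\|w\|_*\lesssim\|\nabla w\|$. By~\eqref{eq:bessel}, $\sum_n\|w_n\|_*^2\le\|w\|_*^2\lesssim\|\nabla w\|^2$. Integration by parts shows that $\nabla(w-S_nw)\perp\Pol_{n+1}^2$. Moreover, $\nabla S_nw$ has degree at most $n+2$, and $\nabla S_{n-1}w$ has degree at most $n+1$. Therefore
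\[
 \nabla S_nw=\Pi_{n+1}\nabla w+\tau_n,\qquad\tau_n=(\Pi_{n+2}-\Pi_{n+1})\nabla w_n.
\]
The $\tau_n$ are mutually orthogonal in $L^2$. By~\eqref{eq:inverse},
\[
 \|\nabla Qw\|\le\|\nabla w\|+\frac1m\Big(\sum_{n=m}^{2m-1}\|\nabla w_n\|^2\Big)^{1/2}\lesssim\|\nabla w\|.
\]

(b) For $w\in H^1_0(0,1)$, integration by parts gives $(S_nw)'=\Pi_{n+1}w'$. Thus $Q$ is uniformly bounded on $H^1_0(0,1)$. For $w\in L^2(0,1)$, we use~\eqref{eq:bessel}, Hardy's inequality, and~\eqref{eq:inverse}:
\[
 \|S_nw\|_*^2\le\|w\|\,\|S_nw/B\|\lesssim\|w\|\,\|(S_nw)'\|\lesssim(n+1)\|w\|\,\|S_nw\|_*.
\]
Hence $\sum_{i<2m}\|w_i\|^2\le\sum_{i<2m}\|w_i\|_*^2\lesssim m^2\|w\|^2$. Since $S_{n-2}w\in\Pol_n$,
\[
 S_nw=\Pi_nw+\tau_n,\qquad\tau_n=(\Pi_{n+2}-\Pi_n)(w_{n-1}+w_n).
\]
The $\tau_n$ with indices of equal parity are mutually orthogonal, so $\|Qw\|\lesssim\|w\|$. The assertion follows from $[L^2,H^1_0]_{1/2}=H^{1/2}_{00}$.
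\end{proof}

\subsection{Saturation and reliability}
For a functional $R$ and a subspace $X\subset H^1_0(\omega_z)$, write $\|R\|_{X'}=\sup_{0\ne v\in X}R(v)/\|\nabla v\|$. The reduction to element and edge problems in the next proof is in the spirit of~\cite{BPS2009,CNSV2017b}.

\begin{lemma}\label{lem:sat}
Let $P\ge1$ and
\[
 R(v)=\sum_{T\ni z}(\rho_T,v)_T+\sum_F(j_F,v)_F,\qquad v\in H^1_0(\omega_z),
\]
where $F$ ranges over the interior edges of the patch, and $\rho_T$ and $j_F$ have degree at most $P$. Then
\begin{equation}\label{eq:psat}
 \|R\|_{H^1_0(\omega_z)'}\lesssim\|R\|_{(V_z^{2P+3})'}.
\end{equation}
Moreover, there is $k_0$, depending only on $\T_0$, such that for $k\ge k_0$,
\begin{equation}\label{eq:hsat}
 \|R\|_{H^1_0(\omega_z)'}\lesssim\|R\|_{(W_z^P)'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be the right-hand side of~\eqref{eq:psat}. For $v\in H^1_0(T)$, Lemma~\ref{lem:moments}(a) with $m=P$ gives $(\rho_T,v)_T=R(Qv)\lesssim D\|\nabla v\|_T$. By (L2), $\rho_T=\operatorname{div}\sigma_T$ with $\sigma_T\in\Pol_{P+1}^2$ and $\|\sigma_T\|_T\lesssim D$. Integration by parts yields
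\begin{equation}\label{eq:flux}
 R(v)=-\sum_T(\sigma_T,\nabla v)_T+\sum_F(\tilde\jmath_F,v)_F,\qquad\tilde\jmath_F\in\Pol_{P+1}.
\end{equation}
For $g\in H^{1/2}_{00}(F)$, take $Qg$ from Lemma~\ref{lem:moments}(b) with $m=P+1$. Extend it by (L1) to the two triangles adjacent to $F$, and by zero elsewhere. This gives $v_F\in V_z^{2P+3}$ with $\|\nabla v_F\|\lesssim\|g\|_{00}$. Hence
\begin{equation}\label{eq:edge}
 |(\tilde\jmath_F,g)_F|=\Big|R(v_F)+\sum_T(\sigma_T,\nabla v_F)_T\Big|\lesssim D\|g\|_{00}.
\end{equation}

Now let $v\in C_c^\infty(\omega_z)$. If $z$ is an interior vertex, set $g(r)=\int_0^1v(r,t)\dd t$ in one fixed triangle of the patch. Otherwise, set $g=0$. Then $g(1)=0$, and $\bar v=g(1-\varphi_z)\in H^1_0(\omega_z)$ satisfies $\|\nabla\bar v\|\lesssim\|\nabla v\|$ by~\eqref{eq:polar}. We claim that on each interior edge $F$ of the patch,
\[
 \|(v-\bar v)|_F\|_{00}\lesssim\|\nabla v\|.
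\]
The $H^{1/2}$ part follows from the trace theorem. The weighted integral at $z$ is bounded by~\eqref{eq:hardy}, applied along a chain of triangles from $F$ to the fixed triangle or to a boundary edge. At the other endpoint of $F$, we apply~\eqref{eq:hardy} to $v-\bar v$, which vanishes on $\partial\omega_z$. This proves the claim, and~\eqref{eq:flux}--\eqref{eq:edge} give $|R(v-\bar v)|\lesssim D\|\nabla v\|$.

It remains to estimate $R(\bar v)$ for an interior vertex. Integration in $t$ gives $R(\bar v)=\int_0^1\pi g\dd r$, where $\pi\in\Pol_{P+1}$ is independent of $g$. Since $g(1)=0$,
\[
 R(\bar v)=-\int_0^1\tilde\pi(r)g'(r)\,r\dd r,\qquad\tilde\pi(r)=\frac1r\int_0^r\pi(s)\dd s\in\Pol_{P+1}.
\]
Replace $g'$ by its $L^2(r\dd r)$ projection onto $\Pol_{P+1}$, and keep $g(1)=0$. This leaves $R(\bar v)$ unchanged, does not increase $\|\nabla\bar v\|$, and produces a function in $V_z^{P+2}$. Hence $|R(\bar v)|\le D\|\nabla\bar v\|$, and~\eqref{eq:psat} follows.

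To prove~\eqref{eq:hsat}, take $v\in V_z^{2P+3}$. Let $Iv\in W_z^P$ be its Lagrange interpolant at equispaced nodes. Scale a triangle $T$ of the patch to unit size, and denote by $C$ constants independent of $P$ and $k$. The nonconstant Taylor coefficients of $v|_T$ at any point of $T$ are bounded by $C^P\|\nabla v\|_T$. On a subtriangle of diameter $h\lesssim2^{-k}$, the remainder $w$ of the Taylor polynomial of degree $P$ therefore satisfies
\[
 |w|+h|\nabla w|\le C^Ph^{P+1}\|\nabla v\|_T.
\]
The equispaced Lagrange basis is bounded by $C^P$, so Markov's inequality gives $\|\nabla Iw\|_{L^\infty}\le C^Ph^{-1}\|w\|_{L^\infty}$ on the subtriangle. Since $v-Iv=w-Iw$ there,
\[
 \|\nabla(v-Iv)\|\le(C2^{-k})^P\|\nabla v\|\le\epsilon\|\nabla v\|,\qquad\epsilon=C2^{-k},
\]
provided that $\epsilon\le1$. Consequently,
\[
 D\le2\|R\|_{(W_z^P)'}+\epsilon\|R\|_{H^1_0(\omega_z)'}.
\]
For $k\ge k_0$, the last term can be absorbed by~\eqref{eq:psat}.
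\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rel}]
Let $\widetilde R$ be the residual $R_\ell$ with $f$ replaced elementwise by $\Pi_{P_\ell}f$. After integration by parts, $\widetilde R$ has the form in Lemma~\ref{lem:sat} on each patch. The elementwise Poincar\'e inequality gives
\[
 \|R_\ell-\widetilde R\|_{H^1_0(\omega_z)'}^2\lesssim\sum_{T\ni z}\osc_{P_\ell}(T)^2.
\]
Thus~\eqref{eq:hsat} implies $\|R_\ell\|_{H^1_0(\omega_z)'}\lesssim\eta_\ell(z)$. Let $c_z$ be the mean of $v$ on $\omega_z$ for interior vertices, and let $c_z=0$ otherwise. Since $\sum_zc_z\varphi_z\in V_\ell$,
\[
 R_\ell(v)=\sum_zR_\ell\big(\varphi_z(v-c_z)\big).
\]
The Poincar\'e and Friedrichs inequalities give $\|\nabla(\varphi_z(v-c_z))\|\lesssim\|\nabla v\|_{\omega_z}$, which proves the assertion.
\end{proof}

\subsection{Conforming and elementwise approximation}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
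Let $\pi_T\in\Pol_P$ minimize $\|\nabla(u-\pi)\|_T$, with the constant chosen so that $w_T=u-\pi_T$ has mean zero on $T$. We regard the exterior of $\Omega$ as one more element, on which $\pi_T=w_T=0$. We remove the jumps of $(\pi_T)$ first at the vertices and then on the edges.

Fix a vertex $z$, and set $a_z=\sum_{T\ni z}\|\nabla w_T\|_T$. Number the elements around $z$ cyclically as $T_1,\ldots,T_m$, with $T_1$ the exterior if $z\in\partial\Omega$. Let $F_i$ be the edge at $z$ between $T_i$ and $T_{i+1}$, parametrized by $r$. The jump
\[
 J_i=(\pi_{T_i}-\pi_{T_{i+1}})|_{F_i}=(w_{T_{i+1}}-w_{T_i})|_{F_i}
\]
is a polynomial of degree $P$ with $\|J_i\|_{H^{1/2}(0,1)}\lesssim a_z$. The average $Ag(r)=r^{-1}\int_0^rg$ preserves degrees and satisfies $(Ag)'=(g-Ag)/r$. By Jensen's inequality,
\begin{equation}\label{eq:average}
 \int_0^1r|(Ag)'|^2\dd r=\int_0^1\frac{|g-Ag|^2}{r}\dd r
 \le\int_0^1\!\!\int_0^1\frac{|g(r)-g(s)|^2}{|r-s|^2}\dd s\dd r.
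\end{equation}
Define $c_1=0$ and $c_{i+1}=c_i+AJ_i$ for $i<m$. Adding $c_i(r)$ to $\pi_{T_i}$ changes the jump on $F_i$ to $J_i-AJ_i$ for $i<m$, and the jump on $F_m$ to
\[
 \sum_{i=1}^mJ_i-\sum_{i<m}(J_i-AJ_i),\qquad\text{where}\quad
 \sum_{i=1}^mJ_i=\sum_{i=1}^m\big(w_{T_i}|_{F_{i-1}}-w_{T_i}|_{F_i}\big).
\]
By~\eqref{eq:average} and~\eqref{eq:hardy}, each new jump $J$ satisfies $\int_0^1J^2/r\dd r\lesssim a_z^2$. Since $|c_i(1)|\lesssim a_z$, this remains true if we add $\tilde c_i(r)=c_i(r)-c_i(1)r$ instead of $c_i(r)$. The correction $\tilde c_i$ has degree $P$, vanishes on the edge opposite to $z$, and satisfies $\int_0^1r|\tilde c_i'|^2\dd r\lesssim a_z^2$. In particular, $|\tilde c_i(r)|^2\lesssim a_z^2\log(1/r)$, so
\[
 \int_0^1\frac{\tilde c_i(r)^2}{1-r}\dd r\lesssim a_z^2.
\]

Add these corrections for all vertices. The function on the exterior remains zero. By the preceding bounds and the trace theorem, the remaining jump on an edge with endpoints $y,z$ is a polynomial of degree $P$ with $\|\cdot\|_{00}$ norm $\lesssim a_y+a_z$. It therefore vanishes at both endpoints. We remove it by an extension (L1) into one adjacent triangle of $\T$. The resulting function $v$ belongs to $V^P(\T)$ and satisfies $\|\nabla(v-\pi_T)\|_T\lesssim\sum_{z\in T}a_z$. This proves the proposition.
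\end{proof}

\begin{remark}[Scope]
The constant $k_0$ plays the role of the interior node property in $h$-adaptivity. It is independent of the data and of the degree, but we have not computed its value. Our results concern the $hp$ decision of Algorithm~\ref{alg:hp} in two dimensions. They do not cover decisions based on smoothness indicators, or the anisotropic refinement needed at edges in three dimensions. We do not claim that the power of the logarithm in Theorem~\ref{thm:near} is sharp.
\end{remark}

\end{document}
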